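\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rE}{\operatorname{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}

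\begin{document}

\title[The factor theorem fails for the double boundary]{The factor theorem fails for the double boundary \\ of a higher rank lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple Lie group $G$ and $H$ the centralizer of a maximal split torus. We construct a continuum of non-homogeneous measurable $\Gamma$-factors of $G/H$. Thus Margulis' factor theorem does not extend from $G/P$ to $G/H$, whatever the rank. We also construct a von Neumann algebra $\rL(\Gamma)\subsetneq M\subset\rL(\Gamma\acts G/H)$ that contains no nonconstant function. For irreducible lattices in products of groups $\PSL_n$, we show that the intermediate subalgebras $M\neq \rL(\Gamma)$ that do come from homogeneous spaces are exactly those containing a nonscalar continuous element.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

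Let $G$ be a connected semisimple real Lie group with trivial center and no compact factors, and let $G_1,\dots,G_d$ be its simple factors. Let $A<G$ be the abelian term of an Iwasawa decomposition and $H=\mathscr Z_G(A)$ its centralizer, so that $H=\prod_i H_i$ with $H_i<G_i$. If $P$ is a minimal parabolic subgroup containing $H$, then $G/H$ is the open conull $G$-orbit in $G/P\times G/P$. We call $G/H$ the {\bf double boundary}. It carries an infinite $G$-invariant measure $m$. All homogeneous spaces are endowed with their invariant measure class.

Let $\Gamma<G$ be a lattice. It is a {\bf higher rank lattice} if it is irreducible and $\dim A\geq2$. A $\Gamma$-{\bf factor} of $G/H$ is a nonsingular $\Gamma$-space $Y$ together with a measure class preserving $\Gamma$-equivariant map $G/H\to Y$. We identify it with the $\Gamma$-invariant von Neumann subalgebra $\rL^\infty(Y)\subset\rL^\infty(G/H)$. Each $\Gamma$-factor gives rise to an intermediate group measure space von Neumann algebra
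$$\rL(\Gamma)\subset\rL(\Gamma\acts Y)\subset\mathscr M,\qquad\text{where }\mathscr M=\rL(\Gamma\acts G/H).$$

\begin{definition}
The factors $G/H\to G/L$, where $H<L<G$ is a closed subgroup, and the corresponding subalgebras $\rL(\Gamma\acts G/L)\subset\mathscr M$ are called {\bf homogeneous}.
\end{definition}

For a higher rank lattice, Margulis proved that all $\Gamma$-factors of $G/P$ are homogeneous \cite[Theorem IV.2.11]{Ma91}. Boutonnet and Houdayer proved the same for all von Neumann algebras between $\rL(\Gamma)$ and $\rL(\Gamma\acts G/P)$ \cite{BH22} (see \cite{BBH21} for simple $G$). This noncommutative factor theorem (NFT) has since been extended in several directions \cite{AJZ26,HL26,Zh26}, all of which concern the boundary $G/P$.

Less is known about $G/H$. Following work of Shalom--Steger and of Furman \cite{Fu06}, Bader, Furman, Gorodnik and Weiss classified the $\Gamma$-factors whose fibers carry an equivariant family of probability measures \cite{BFGW12}. Houdayer and Ioana showed that the automorphisms of $\mathscr M$ fixing $\rL(\Gamma)$ pointwise form a copy of the Weyl group \cite{HI25}. These rigidity results leave the following problem open.

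\begin{question}
Let $\Gamma<G$ be a higher rank lattice. Is every $\Gamma$-factor of $G/H$ homogeneous? Is every von Neumann algebra $\rL(\Gamma)\subset M\subset\mathscr M$ homogeneous?
\end{question}

To our knowledge, the conjecture that the first part has a positive answer is due to Shalom (see \cite{HI25}). The formulation above is ours. Our main result is that the answer is negative for every lattice.

\begin{letterthm}[Exotic factors]\label{thmA}
Let $\Gamma<G$ be any lattice. There are continuum many distinct $\Gamma$-factors $G/H\to Y$ with countably infinite fibers. For none of them is $Y$ isomorphic, as a $\Gamma$-space, to $G/L$ for a closed subgroup $H<L<G$.
\end{letterthm}

Theorem \ref{thmA} also answers the second part of the question. One could still hope that every intermediate subalgebra comes from some factor, homogeneous or not. This fails too.

\begin{letterthm}[Exotic subalgebras]\label{thmB}
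Let $\Gamma<G$ be any lattice. There is a von Neumann algebra $\rL(\Gamma)\subsetneq M\subset\mathscr M$ such that $M\cap\rL^\infty(G/H)=\C1$. In particular, $M$ is not of the form $\rL(\Gamma\acts Y)$ for any $\Gamma$-factor $Y$ of $G/H$.
\end{letterthm}

An intermediate subalgebra with trivial intersection with the Cartan subalgebra was recently found by Chifan and Flood for a probability measure preserving action of a wreath product \cite{CF26}. The construction here is unrelated to theirs.

The proof of the NFT for lattices in products \cite{BH22} suggests where the line between rigid and exotic subalgebras should lie. That proof first finds an element of $M$ on which conjugation by $\Gamma$ extends continuously to a factor $G_i$. It then shows that such an element is a function, and that one such function determines the structure of $M$. Denote by $u_\gamma$ the canonical unitaries of $\rL(\Gamma)$ and by $p_i:G\to G_i$ the projections.

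\begin{definition}
Assume that $\Gamma$ is irreducible and $d\geq2$. An element $x$ of a von Neumann algebra $M\supset\rL(\Gamma)$ is $G_i$-{\bf continuous} if there is a $\ast$-strongly continuous map $G_i\to M:g\mapsto x(g)$ such that $x(p_i(\gamma))=u_\gamma xu_\gamma^*$ for all $\gamma\in\Gamma$.
\end{definition}

In \cite{BBHP20,BH22}, the definition asks only for continuity at the identity, and the extension to $G_i$ is a theorem. Here we include it in the definition.

\begin{letterthm}[NFT in the presence of a continuous element]\label{thmC}
Assume that $\Gamma$ is irreducible and $d\geq2$. Let $\rL(\Gamma)\subsetneq M\subset\mathscr M$ be a von Neumann algebra.
\begin{itemize}
\item[(i)] If $M$ is homogeneous, then for some $i$ it contains a nonscalar $G_i$-continuous element.
\item[(ii)] If $M$ contains a nonscalar $G_i$-continuous element, then $M=\rL(\Gamma\acts Y)$ for some $\Gamma$-factor $Y$ of $G/H$. If in addition $G_i$ is $\PSL_n(\R)$ or $\PSL_n(\C)$, then $M$ is homogeneous.
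\end{itemize}
\end{letterthm}

So for lattices such as $\PSL_n(\mathbb Z[\sqrt2])$, continuous elements detect homogeneity exactly. For these lattices, the algebras given by Theorems \ref{thmA} and \ref{thmB} have only scalar continuous elements. Hence they cannot be mapped onto a homogeneous subalgebra by any isomorphism fixing $\rL(\Gamma)$ pointwise. For general $G$, we show that an exotic subalgebra cannot meet the boundary.

\begin{letterthm}[NFT for subalgebras meeting the boundary]\label{thmD}
Let $\Gamma<G$ be a higher rank lattice and $\rL(\Gamma)\subset M\subset\mathscr M$ a von Neumann algebra. If $M\cap\rL(\Gamma\acts G/P)\neq\rL(\Gamma)$ for some minimal parabolic subgroup $P$ containing $H$, then $M$ is homogeneous.
\end{letterthm}

Theorems \ref{thmC} and \ref{thmD} follow the strategy of \cite{BH22}. We compute the continuous elements of $\mathscr M$ by pushing Fourier coefficients to infinity along conjugacy classes, as is done there. We then use Suzuki's theorem \cite{Su18} and a fibered form of Margulis' contraction argument, in the spirit of \cite{NZ02}.

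For Theorems \ref{thmA} and \ref{thmB}, we glue points of $G/H$ in pairs by an involution $\phi$ of a small set, and then by all $\Gamma$-conjugates of $\phi$. The difficulty is to keep the quotient from collapsing. If the image of a point under $\phi$ were drawn afresh at each use, the chains of gluings would form a branching random walk on $G/H$. This walk is transient because the Harish-Chandra function is integrable on $H$. The main step is to remove the randomness, one scale at a time, without losing transience. Several ingredients have precedents. Margulis used integrability of matrix coefficients along a subgroup to obtain measurably proper actions \cite{Ma97}. The spectral criterion for transience of branching random walks goes back to \cite{BP94}. The almost independent partitions that we use are of the kind found in \cite{AW13,Po14}.

{\hypersetup{linkcolor=black}\tableofcontents}

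\section{Continuous elements in noncommutative double boundaries}

We use the following standard facts.
\begin{itemize}
\item[(F1)] (Howe--Moore, see \cite[Chapter 2]{Zi84}.) In a unitary representation of $G$, a vector fixed by $a\in A$ is fixed by every $G_i$ such that $p_i(a)\neq e$. In particular, $\Gamma\acts G/H$ is ergodic. If $\Gamma$ is irreducible, every $a\in A\setminus\{e\}$ is mixing on $\Gamma\backslash G$.
\item[(F2)] (\cite{TT71}.) If $L$ is a closed subgroup of a Lie group $R$, the $R$-invariant von Neumann subalgebras of $\rL^\infty(R/L)$ are the algebras $\rL^\infty(R/R')$ with $L<R'<R$ closed.
\item[(F3)] The action $\Gamma\acts G/H$ is essentially free. If $\Gamma$ is irreducible, so is $\Gamma\acts G/L$ for every closed subgroup $L\neq G$. Indeed, in both cases $\Gamma$ acts faithfully and analytically on a connected manifold.
\end{itemize}

In this section, $\Gamma$ is a higher rank lattice. When $d\geq2$, each $p_i|_\Gamma$ is injective with dense image. Our first result is the counterpart for $G/H$ of \cite[Theorem 2.1]{BH22}.

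\begin{thm}\label{thm-continuous}
Assume that $d\geq2$. The $G_i$-continuous elements of $\mathscr M$ are exactly the elements of $\rL^\infty(G_i/H_i)$.
\end{thm}

\begin{proof}
Elements of $\rL^\infty(G_i/H_i)$ are clearly $G_i$-continuous. For the converse, take $i=1$ and write $G=G_1\times G'$, $H=H_1\times H'$ and $X=G/H=X_1\times X'$. Fix a probability measure $\nu$ in the class of $m$. Let $\rE:\mathscr M\to\rL^\infty(X)$ be the canonical expectation, $\sigma$ the action of $\Gamma$ on $\rL^\infty(X)$, and $\pi$ the conjugation representation of $\Gamma$ on $\ell^2(\Gamma)$.

For $x\in\mathscr M$, set $x_h=\rE(xu_h^*)$ and $\widehat x(y)=(x_h(y))_{h\in\Gamma}$. We have $\sum_h|x_h|^2=\rE(xx^*)$. So $\widehat x:X\to\ell^2(\Gamma)$ is bounded by $\|x\|$, and $x\mapsto\widehat x\in\rL^2(X,\nu;\ell^2(\Gamma))$ is $\ast$-strongly continuous on bounded sets. Conjugating $x$ by $u_\gamma$ replaces $\widehat x$ with $y\mapsto\pi_\gamma\widehat x(\gamma^{-1}y)$.

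Let $x$ be $G_1$-continuous. By density of $p_1(\Gamma)$, we have $\|x(g)\|\leq\|x\|$ and $x(p_1(\gamma)g)=u_\gamma x(g)u_\gamma^*$ for all $g\in G_1$ and $\gamma\in\Gamma$. Choose a bounded Borel map $\Psi:G_1\times X\to\ell^2(\Gamma)$ with $\Psi(g,\cdot)=\widehat{x(g)}$ for almost every $g$. For almost every $y_1\in X_1$, the map
$$\Phi_{y_1}:G\to\ell^2(\Gamma):(g_1,g')\mapsto\Psi(g_1,(g_1y_1,g'H'))$$
satisfies $\Phi_{y_1}(\gamma g)=\pi_\gamma\Phi_{y_1}(g)$ almost everywhere. It is therefore a vector in the representation of $G$ induced from $\pi$. This vector is fixed by $H'$, hence by $G'$ by (F1). Thus $\widehat{x(g)}$ does not depend on the $X'$-coordinate for almost every $g$, and then for every $g$ by continuity. Taking $g=e$ gives $x_h\in\rL^\infty(X_1)$ for all $h\in\Gamma$.

Let $h\neq e$. The centralizer of $p_1(h)$ in $G_1$ is closed with empty interior, so finitely many of its cosets cannot cover the intersection of $p_1(\Gamma)$ with a nonempty open set. We can thus choose $\gamma_n\in\Gamma$ inductively so that $p_1(\gamma_n)\to e$ and the elements $h_n=\gamma_nh\gamma_n^{-1}$ are pairwise distinct. Since $u_{\gamma_n}xu_{\gamma_n}^*\to x$, comparing the coefficients at $h_n$ gives $\|\sigma_{\gamma_n}(x_h)-x_{h_n}\|_2\to0$. Now $\|x_{h_n}\|_2\to0$ by square summability, while $\sigma_{\gamma_n}(x_h)\to x_h$ because $x_h\in\rL^\infty(X_1)$. Hence $x_h=0$, and $x=x_e\in\rL^\infty(X_1)$.
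\end{proof}

The next result propagates homogeneity from a subalgebra to the whole algebra.

\begin{thm}\label{thm-relative}
Let $H<R_0<G$ be a closed subgroup that either normalizes a nontrivial subgroup of $A$ or is contained in a proper parabolic subgroup. Then every $\Gamma$-invariant von Neumann algebra $\rL^\infty(G/R_0)\subset D\subset\rL^\infty(G/H)$ is $G$-invariant.
\end{thm}

By (F2), the $G$-translates of $D$ generate an algebra $\rL^\infty(G/L)$ and intersect in an algebra $\rL^\infty(G/R)$, where $H<L<R<R_0$. Viewing elements of $D$ as functions on $G$, the group $L$ consists of the right translations that fix all of them. We must show that the fiber $Z=R/L\subset G/L$ is a point. Fix a probability measure $\eta$ in the invariant class of $Z$.

\begin{lem}\label{lem-contraction}
Let $a\in A\setminus\{e\}$ be such that $q(z)=\lim_na^nz$ exists for every $z\in Z$. Then $q$ is $\eta$-essentially constant.
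\end{lem}

\begin{proof}
Let $\mathscr D$ be a countable $\Gamma$-invariant unital $\ast$-algebra over $\mathbb Q[{\rm i}]$ of bounded Borel functions on $G/L$ whose classes generate $D$. For a function $f$ on $G/L$ and $g\in G$, define $f^g(z)=f(gz)$ for $z\in Z$. Let $D_g\subset\rL^\infty(Z)$ be the von Neumann algebra generated by $\{f^g\mid f\in\mathscr D\}$, and set
$$\Delta(g,\psi)=\inf_{f\in\mathscr D}\|\psi-f^g\|_{\rL^2(\eta)},\qquad\psi\in\rL^2(Z,\eta).$$
The function $\Delta$ is Borel and left $\Gamma$-invariant in $g$, and $1$-Lipschitz in $\psi$. A bounded $\psi$ lies in $D_g$ if and only if $\Delta(g,\psi)=0$. For $r\in R$, we have $D_{gr}=\{\psi(r\,\cdot)\mid\psi\in D_g\}$.

We first observe that a bounded Borel function $f$ on $G/L$ belongs to $D$ as soon as $f^g\in D_g$ for almost every $g$. This condition on $g$ is right $R$-invariant. So, given a Borel section $\varsigma:G/R\to G$, it holds at $\varsigma(y)$ for almost every $y$. Use $\varsigma$ to identify $G/L$ with $G/R\times Z$. For every $\varepsilon>0$, we can partition $G/R$ into countably many Borel sets, on each of which $f^{\varsigma(y)}$ is $\varepsilon$-close to $f_0^{\varsigma(y)}$ for a single $f_0\in\mathscr D$. As $\rL^\infty(G/R)\subset D$, it follows that $f$ lies in the $\rL^2$-closure of $D$, hence in $D$.

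Set $\overline\Delta(\psi)=\int_{\Gamma\backslash G}\Delta(g,\psi)\dd g$ and $D_\infty=\{\psi\in\rL^\infty(Z)\mid\overline\Delta(\psi)=0\}$. This is an $R$-invariant von Neumann algebra, so $D_\infty=\rL^\infty(R/R')$ for some closed $L<R'<R$. By separability, $D_\infty\subset D_g$ for almost every $g$. The observation above gives $\rL^\infty(G/R')\subset D$. Hence $R'=R$ and $D_\infty=\C1$.

Fix $f\in\mathscr D$ and a probability measure $\nu$ on $G$ equivalent to the Haar measure. Set $\psi_g=f^g\circ q$. For each $z$, the sequence $a^nz$ lifts to a convergent sequence in $R$. By continuity of right translations, $f(ga^nz)\to f(gq(z))$ in $\rL^2(G,\nu)$. Integrating in $z$ yields
$$\int_G\Delta(ga^n,\psi_g)\dd\nu(g)\leq\int_G\|\psi_g-f^{ga^n}\|_{\rL^2(\eta)}\dd\nu(g)\to0.$$
On the other hand, since $a$ is mixing, $\int_B\Delta(ga^n,\psi)\dd\nu(g)\to\nu(B)\overline\Delta(\psi)$ for each Borel set $B\subset G$ and each fixed $\psi$. Approximating $g\mapsto\psi_g$ by simple functions, we see that the left-hand side above tends to $\int_G\overline\Delta(\psi_g)\dd\nu(g)$. Therefore $\psi_g\in D_\infty=\C1$ for almost every $g$.

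By Fubini's theorem, for almost every $(z,z')$ and all $f\in\mathscr D$, we have $f(gq(z))=f(gq(z'))$ for almost every $g$. By the description of $L$, this means that $q(z)=q(z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-relative}]
Suppose that $R_0$ normalizes a nontrivial subgroup of $A$. This subgroup is contained in $L$ and normal in $R$, so it acts trivially on $Z$. By Lemma \ref{lem-contraction}, the identity map of $Z$ is essentially constant, and $Z$ is a point.

Suppose now that $R_0$ is contained in a proper parabolic subgroup $Q$. Choose $a\in A\setminus\{e\}$ such that $a^nga^{-n}$ converges, for every $g\in Q$, to the Levi component $\overline g$ of $g$. Then $a^nrL\to\overline rL$ for all $r\in R$. The limit map is continuous, so it is constant by Lemma \ref{lem-contraction}. Thus $a^nz\to eL$ for every $z\in Z$.

Denote Lie algebras by Gothic letters. Let $\mathfrak v$ be an $\Ad(A)$-invariant complement of $\mathfrak l$ in $\mathfrak r$. The map $\epsilon:\mathfrak v\to Z:v\mapsto\exp(v)L$ is $A$-equivariant and is a local diffeomorphism at $0$. Since every $a$-orbit converges to $eL$, the map $\epsilon$ is onto. Assume by contradiction that $\mathfrak v\neq0$, and let $\Sigma$ be the set of weights of $\mathfrak a$ on $\mathfrak v$. These weights are nonzero because $\mathfrak h\subset\mathfrak l$. The closed cone
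$$\{t\in\mathfrak a\mid\alpha(t)\leq0\text{ for all }\alpha\in\Sigma\}$$
contains $\log a$ and differs from $\mathfrak a$. As $\dim\mathfrak a\geq2$, it has a nonzero boundary point $t$, at which some $\alpha\in\Sigma$ vanishes. Set $b=\exp(t)$. Then $\Ad(b)^n$ converges on $\mathfrak v$ to a nonzero projection $\Pi$, and so $b^n\epsilon(v)\to\epsilon(\Pi v)$ for all $v\in\mathfrak v$. This limit map is not essentially constant near $eL$, which contradicts Lemma \ref{lem-contraction}.
\end{proof}

\section{Transient involutions}

In this section, $\Gamma$ is an arbitrary countable group and $\Gamma\acts(X,m)$ is an ergodic, essentially free, measure preserving action on a nonatomic standard $\sigma$-finite measure space.

For $\nu:\Gamma\to[0,+\infty]$, let $\|\nu\|_\lambda\in[0,+\infty]$ be the norm of left convolution by $\nu$ on $\ell^2(\Gamma)$. On nonnegative functions, this norm is monotone, subadditive and submultiplicative, and $\nu(e)\leq\|\nu\|_\lambda\leq\|\nu\|_1$.

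\begin{definition}
Let $\Omega\subset X$ be a Borel set with $m(\Omega)=1$, and set $\mu(g)=m(\Omega\cap g\Omega)$ for $g\in\Gamma$. We call $\Omega$ {\bf tempered} if
$$\inf\{\|\mu\one_{\Gamma\setminus F}\|_\lambda\mid F\subset\Gamma\text{ finite}\}=0.$$
\end{definition}

Fix a tempered set $\Omega$, and note that $\|\mu\|_\lambda<\infty$. Let $\tG=\Gamma\ast\langle s\mid s^2\rangle$. Each $w\in\tG$ has a unique reduced form
$$w=g_0sg_1\cdots sg_n,\qquad n\geq0,\quad g_0,\dots,g_n\in\Gamma,\quad g_1,\dots,g_{n-1}\neq e,$$
and we write $|w|=n$. Given a nonnegative function $\theta\in\ell^1(\Gamma)$, we set
$$\theta_w=\delta_{g_0}\ast\theta\ast\delta_{g_1}\ast\cdots\ast\theta\ast\delta_{g_n}.$$

Let $\phi$ be a measure preserving Borel involution of a set $U\subset\Omega$. Substituting $\phi$ for $s$ in the reduced form of $w$ defines a measure preserving partial bijection $x\mapsto wx$ of $X$, whose domain we denote by $X_w$. This is a partial action: if $x\in X_w$ and $wx\in X_v$, then $x\in X_{vw}$ and $(vw)x=v(wx)$. We set $\Omega_w=\{x\in\Omega\cap X_w\mid wx\in\Omega\}$.

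\begin{thm}\label{thm-involution}
For every nonnegative $\theta\in\ell^1(\Gamma)$ and every $\varepsilon>0$, there are a nonnull Borel set $U\subset\Omega$ and a measure preserving Borel involution $\phi$ of $U$ such that
$$\sum_{w\in\tG\setminus\Gamma}\theta_w(e)\,m(\Omega_w)\leq\varepsilon.$$
\end{thm}

We obtain $\phi$ as a limit of integral operators. For $g\in\Gamma$, let $T_g$ be the compression to $\rL^2(\Omega)$ of the Koopman operator $\xi\mapsto\xi(g^{-1}\cdot)$. For a positivity preserving bounded operator $K$ on $\rL^2(\Omega)$ and a reduced word $w=g_0sg_1\cdots sg_n$, define
$$K[w]=\langle T_{g_0}KT_{g_1}\cdots KT_{g_n}\one,\one\rangle,$$
$$\nu_n^K=\sum_{|w|=n}K[w]\,\theta_w,\qquad r_n(K)=\|\nu_n^K\|_\lambda,\qquad r(K)=\sum_{n\geq1}r_n(K).$$
Observe that
\begin{equation}\label{eq-green}
\sum_{w\in\tG\setminus\Gamma}\theta_w(e)K[w]\leq r(K).
\end{equation}

We say that $K$ is $\kappa$-{\bf bounded} if it is an integral operator whose kernel takes values in $[0,\kappa]$. In that case, $K\xi\leq\kappa\langle\xi,\one\rangle\one$ for $\xi\geq0$. Applying this to all occurrences of $K$ in $K[w]$ gives
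\begin{equation}\label{eq-crude}
K[w]\leq\kappa^n\mu(g_0)\cdots\mu(g_n),\qquad r_n(K)\leq(\kappa\|\theta\|_1)^n\|\mu\|_\lambda^{n+1}.
\end{equation}
Applying it to a single occurrence gives $\nu^K_{n+\ell+1}\leq\kappa\,\nu^K_n\ast\theta\ast\nu^K_\ell$, and so
\begin{equation}\label{eq-submult}
r_{n+\ell+1}(K)\leq\kappa\|\theta\|_1\,r_n(K)\,r_\ell(K)\qquad(n,\ell\geq0).
\end{equation}

The point of the next lemma is that $\kappa$ may be arbitrarily large.

\begin{lem}\label{lem-continuity}
Let $K$ and $K_j$, $j\geq1$, be $\kappa$-bounded operators such that $K_j[w]\to K[w]$ for every $w\in\tG$. If $r(K)<\infty$, then $r(K_j)\to r(K)$.
\end{lem}

\begin{proof}
Set $c=\kappa\|\theta\|_1$. Fix $n$ and a finite set $F\subset\Gamma$. By \eqref{eq-crude}, the words with at least one letter $g_i\notin F$ contribute to $\nu_n^K$, and to each $\nu_n^{K_j}$, a function of norm at most
$$(n+1)\,c^n\,\|\mu\|_\lambda^n\,\|\mu\one_{\Gamma\setminus F}\|_\lambda.$$
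This can be made arbitrarily small because $\Omega$ is tempered. The other words are finite in number, so their contribution converges in $\ell^1(\Gamma)$. Hence $r_n(K_j)\to r_n(K)$ for every $n$.

Since $r(K)<\infty$, there is $\ell$ with $c\,r_\ell(K)<1/2$. For all large $j$, we get $c\,r_\ell(K_j)<1/2$, and \eqref{eq-submult} gives $r_{n+\ell+1}(K_j)\leq r_n(K_j)/2$ for all $n\geq0$. Together with \eqref{eq-crude} for $n\leq\ell$, this bounds $(r_n(K_j))_n$ by a summable sequence independent of $j$. We conclude by dominated convergence.
\end{proof}

The following lemma removes the randomness of a kernel at one scale.

\begin{lem}\label{lem-refinement}
Let $(C_a)_{a\in I}$ be a finite partition of $\Omega$ into nonnull Borel sets. Let $(m_{ab})_{a,b\in I}$ be a symmetric nonnegative matrix with $\sum_bm_{ab}\leq m(C_a)$ for all $a$. Let $K$ be the operator with kernel
$$\sum_{a,b}\frac{m_{ab}}{m(C_a)m(C_b)}\one_{C_a\times C_b},$$
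and assume that $r(K)<\varepsilon$. Then there are pairwise disjoint Borel sets $C_{ab}\subset C_a$ with $m(C_{ab})=m_{ab}$ such that the operator $K'$ with kernel $\sum_{m_{ab}>0}m_{ab}^{-1}\one_{C_{ab}\times C_{ba}}$ satisfies $r(K')<\varepsilon$.
\end{lem}

\begin{proof}
Set $t_{ab}=m_{ab}/m(C_a)$ for $b\in I$, and add a label $\ast$ with $t_{a\ast}=1-\sum_{b\in I}t_{ab}$. We first construct partitions $C_a=\bigsqcup_{b\in I\cup\{\ast\}}C^j_{ab}$, for $j\geq1$, such that $m(C^j_{ab})=t_{ab}m(C_a)$ and
\begin{equation}\label{eq-independence}
\lim_jm(C^j_{ab}\cap gC^j_{a'b'})=t_{ab}t_{a'b'}\,m(C_a\cap gC_{a'})\qquad\text{for all }g\neq e.
\end{equation}
Take an increasing sequence of finite Borel partitions of $\Omega$ that refine $(C_a)_a$ and separate points. Label the cells of the $j$-th partition independently at random, a cell contained in $C_a$ receiving the label $b$ with probability $t_{ab}$. Let $C^j_{ab}$ be the union of the cells in $C_a$ with label $b$.

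Let $g\neq e$. For almost every $(x,y)\in(C_a\cap gC_{a'})^2$, the four points $x,g^{-1}x,y,g^{-1}y$ are distinct, so their labels are independent for large $j$. By dominated convergence, the first two moments of the random variable $m(C^j_{ab}\cap gC^j_{a'b'})$ tend to the right-hand side of \eqref{eq-independence} and to its square. So \eqref{eq-independence} holds in probability. Likewise, $m(C^j_{ab})\to t_{ab}m(C_a)$ in probability. Along a subsequence, these countably many convergences hold almost surely, and we fix such an outcome. As $m$ is nonatomic, we may modify the partitions on sets of measure tending to $0$ so that $m(C^j_{ab})=t_{ab}m(C_a)$ exactly.

Set $\xi_{ab}=t_{ab}\one_{C_a}$ and $\xi^j_{ab}=\one_{C^j_{ab}}$. The kernel of $K$ equals $\sum m_{ab}^{-1}\xi_{ab}\otimes\xi_{ba}$, the sum being over $a,b\in I$ with $m_{ab}>0$. Let $K_j$ be the operator with kernel $\sum m_{ab}^{-1}\xi^j_{ab}\otimes\xi^j_{ba}$. All these operators are $\kappa$-bounded, where $\kappa$ is the largest of the numbers $m_{ab}^{-1}$. For a reduced word $w$ with $|w|=n\geq1$, the number $K_j[w]$ is a fixed finite linear combination of products
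$$\langle T_{g_0}\xi^j_{a_1b_1},\one\rangle\,\langle T_{g_1}\xi^j_{a_2b_2},\xi^j_{b_1a_1}\rangle\cdots\langle T_{g_{n-1}}\xi^j_{a_nb_n},\xi^j_{b_{n-1}a_{n-1}}\rangle\,\langle T_{g_n}\one,\xi^j_{b_na_n}\rangle,$$
and $K[w]$ is the same expression with $\xi$ in place of $\xi^j$. The middle terms converge to their counterparts by \eqref{eq-independence}, because $g_1,\dots,g_{n-1}\neq e$. Each of the two extreme terms equals its counterpart if the group element is $e$. Otherwise it converges to it, as one sees by summing \eqref{eq-independence} over one pair of indices. Thus $K_j[w]\to K[w]$. By Lemma \ref{lem-continuity}, we can take $K'=K_j$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-involution}]
Let $(B_n)_{n\geq1}$ be a sequence generating the Borel $\sigma$-algebra of $\Omega$. We ignore null sets. We construct a nonnull set $U\subset\Omega$, finite partitions $\mathscr P_n$ of $U$ and involutions $\iota_n$ of $\mathscr P_n$ such that:
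\begin{itemize}
\item[(a)] $m(\iota_nC)=m(C)$ for all $C\in\mathscr P_n$;
\item[(b)] the operator $K_n$ with kernel $\sum_{C\in\mathscr P_n}m(C)^{-1}\one_{C\times\iota_nC}$ satisfies $r(K_n)<\varepsilon$;
\item[(c)] $\mathscr P_{n+1}$ refines $\mathscr P_n$, and $B_n\cap U$ is a union of cells of $\mathscr P_{n+1}$;
\item[(d)] if $C'\in\mathscr P_{n+1}$ is contained in $C\in\mathscr P_n$, then $\iota_{n+1}C'\subset\iota_nC$.
\end{itemize}

By \eqref{eq-crude}, the operator $K_0$ with constant kernel $p\in(0,1)$ satisfies $r(K_0)<\varepsilon$ if $p$ is small enough. Lemma \ref{lem-refinement}, applied to $K_0$ and the trivial partition, gives a set $U$ of measure $p$ such that $\mathscr P_1=\{U\}$ satisfies (a) and (b).

Given $(\mathscr P_n,\iota_n)$, let $(C_a)_a$ be the partition of $\Omega$ generated by $\mathscr P_n$ and $B_n$. The kernel of $K_n$ is constant on each $C_a\times C_b$. Let $m_{ab}$ be its integral over this set. The matrix $(m_{ab})$ is symmetric, and $\sum_bm_{ab}$ equals $m(C_a)$ if $C_a\subset U$ and $0$ otherwise. Apply Lemma \ref{lem-refinement}. The nonnull sets $C_{ab}$ form a partition $\mathscr P_{n+1}$ of $U$, and we set $\iota_{n+1}C_{ab}=C_{ba}$. Properties (a), (b) and (c) are clear. Property (d) holds because $m_{ab}>0$ and $C_a\subset C$ force $C_b\subset\iota_nC$.

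By (a), (c) and (d), the maps $\iota_n$ define a measure preserving involution of a dense Boolean subalgebra of the measure algebra of $U$. It extends to the whole measure algebra, and is thus induced by a measure preserving Borel involution $\phi$ of $U$. Define $K_\phi\xi=\xi\circ\phi$ on $U$ and $K_\phi\xi=0$ on $\Omega\setminus U$. Then $K_n=K_\phi e_n$, where $e_n$ is the orthogonal projection onto the span of $\{\one_C\mid C\in\mathscr P_n\}$. So the contractions $K_n$ converge strongly to $K_\phi$. It follows that $K_n[w]\to K_\phi[w]=m(\Omega_w)$ for every $w$. We conclude by (b), \eqref{eq-green} and Fatou's lemma.
\end{proof}

\begin{cor}\label{cor-exotic}
Assume that $X$ contains a tempered set.
\begin{itemize}
\item[(i)] There are continuum many distinct $\Gamma$-factors $X\to Y$ with countably infinite fibers. More precisely, each is the quotient by a measure preserving Borel equivalence relation with countably infinite classes.
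\item[(ii)] There is a von Neumann algebra $\rL(\Gamma)\subsetneq M\subset\rL(\Gamma\acts X)$ with $M\cap\rL^\infty(X)=\C1$.
\end{itemize}
\end{cor}

\begin{proof}
Let $\rho$ be the right regular representation of $\Gamma$. We first choose a unitary $\omega=\sum_h\alpha(h)\rho_h$ with $\alpha\in\ell^1(\Gamma)$ nowhere zero. For this, take $\beta\in\ell^1(\Gamma)$ symmetric and strictly positive. Each coefficient of $\exp({\rm i}t\sum_h\beta(h)\rho_h)$ is an entire function of $t$ with nonzero derivative at $0$. So all but countably many $t\in\R$ give a suitable $\omega$.

Apply Theorem \ref{thm-involution} with $\theta(h)=\delta_e(h)+|\alpha(h)|+|\alpha(h^{-1})|$ and $\varepsilon=1/4$. Set
$$S=\sum_{w\in\tG\setminus\Gamma}\theta_w(e)\one_{\Omega_w},\qquad\Omega_0=\{x\in\Omega\mid S(x)\leq1/2\}.$$
Then $m(\Omega_0)\geq1/2$, so $\Gamma\Omega_0$ is conull by ergodicity. After discarding a $\tG$-invariant null set, we may assume that $X=\Gamma\Omega_0$.

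Let $N$ be the kernel of the homomorphism $\tG\to\Gamma$ that is the identity on $\Gamma$ and sends $s$ to $e$. For $w\in N\setminus\{e\}$, we have $w\notin\Gamma$ and $\theta_w(e)\geq1$, so $\Omega_w\cap\Omega_0=\emptyset$. Conjugating by $g\in\Gamma$, we obtain:
\begin{equation}\label{eq-wandering}
\text{if }w\in N,\ x\in X_w\text{ and }x,wx\in g\Omega_0,\text{ then }w=e.
\end{equation}
In particular, the partial action of $N$ is free. As $s\in N$, the involution $\phi$ has no fixed point, and we can write $U=U_+\sqcup\phi(U_+)$ with $U_+$ Borel.

(i) Let $V\subset U$ be a nonnull $\phi$-invariant Borel set. Let $\mathscr E_V$ be the orbit equivalence relation of the partial action of $N$ defined by $\phi|_V$, which is a restriction of the one defined by $\phi$. This relation is Borel and measure preserving, and it has countable classes. It is $\Gamma$-invariant because $N$ is normal in $\tG$. Enumerate $\Gamma=\{\gamma_k\}_k$. By \eqref{eq-wandering}, each set $\gamma_k\Omega_0$ meets each class at most once, and these sets cover $X$. Selecting in each class its point in the first set $\gamma_k\Omega_0$ that it meets, we obtain a Borel transversal. Therefore $Y_V=X/\mathscr E_V$ is a standard Borel space and $X\to Y_V$ is a $\Gamma$-factor.

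The set $V$ contains infinitely many disjoint nonnull sets, and almost every $\Gamma$-orbit meets each of them. So for almost every $x$, there are infinitely many $g\in\Gamma$ with $g^{-1}x\in V$. The corresponding points $gsg^{-1}x$ lie in the class of $x$, and they are pairwise distinct by freeness. Thus almost every class is infinite.

Let $V'$ be another such set, with $m(V\setminus V')>0$. For $u\in V\setminus V'$, we have $(u,\phi u)\in\mathscr E_V$. On the other hand $(u,\phi u)\notin\mathscr E_{V'}$, since by freeness $s$ is the only element of $N$ mapping $u$ to $\phi u$. Hence $\rL^\infty(Y_{V'})\not\subset\rL^\infty(Y_V)$. The sets $V=B\cup\phi(B)$, with $B\subset U_+$ of varying measure, thus give continuum many distinct factors.

(ii) By the commutation theorem \cite[Proposition V.7.14]{Ta79}, we can identify $\rL(\Gamma\acts X)$ with the algebra of bounded measurable maps $T:X\to\mathbf B(\ell^2(\Gamma))$ such that $T(gx)=\rho_gT(x)\rho_g^*$ for all $g\in\Gamma$ and almost every $x$. The subalgebra $\rL(\Gamma)$ consists of the constant such maps, and $f\in\rL^\infty(X)$ corresponds to the map given by $T(x)\delta_g=f(gx)\delta_g$. Define
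$$M=\{T\in\rL(\Gamma\acts X)\mid T(\phi u)=\omega T(u)\omega^*\text{ for almost every }u\in U_+\}.$$
This is a von Neumann algebra. It contains $\rL(\Gamma)$ because $\omega$ commutes with $\rL(\Gamma)$.

Let $f\in M\cap\rL^\infty(X)$. All matrix entries of $\omega$ are nonzero, so the relation $T(\phi u)\omega=\omega T(u)$ gives $f(g'\phi u)=f(gu)$ for all $g,g'\in\Gamma$ and almost every $u\in U_+$. As $\Gamma U_+$ is conull, $f$ is $\Gamma$-invariant, hence constant.

It remains to find an element of $M\setminus\rL(\Gamma)$. Set $c(g,x)=\rho_g$ for $g\in\Gamma$, and $c(s,u)=\omega$, $c(s,\phi u)=\omega^*$ for $u\in U_+$. Multiplying along reduced words, we define unitaries $c(w,x)$ for $x\in X_w$. They satisfy $c(vw,x)=c(v,wx)c(w,x)$ whenever the right-hand side is defined. Set $\tau(w,x)=|\langle c(w,x)\delta_e,\delta_e\rangle|\leq1$. Then $\tau(w,x)=0$ for $w\in\Gamma\setminus\{e\}$. Expanding $\omega$ and $\omega^*$ shows that $\tau(w,x)\leq\theta_w(e)$ for $w\notin\Gamma$. Hence
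\begin{equation}\label{eq-rows}
\sum_{w\neq e,\ y\in\Omega_w}\tau(w,y)\leq S(y)\leq\frac12\qquad\text{for all }y\in\Omega_0.
\end{equation}

Choose a Borel set $\Omega_1\subset\Omega_0$ with $0<m(\Omega_1)<m(\Omega_0)$. For $x\in X$, let $W(x)$ be the set of $w\in\tG$ such that $x\in X_w$ and $wx\in\Omega_1$. Define
$$\xi_{w,x}=c(w,x)^*\delta_e,\qquad T(x)=\sum_{w\in W(x)}\langle\,\cdot\,,\xi_{w,x}\rangle\,\xi_{w,x}.$$
For $w,w'\in W(x)$, we have $|\langle\xi_{w,x},\xi_{w',x}\rangle|=\tau(w'w^{-1},wx)$. By \eqref{eq-rows} with $y=wx$, the absolute row sums of the Gram matrix of $(\xi_{w,x})_{w\in W(x)}$ are at most $3/2$. By Schur's test, the series defining $T(x)$ converges strongly and $\|T(x)\|\leq3/2$.

For $x\in X_v$, the map $w\mapsto wv^{-1}$ is a bijection from $W(x)$ onto $W(vx)$, and $\xi_{wv^{-1},vx}=c(v,x)\xi_{w,x}$. Thus $T(vx)=c(v,x)T(x)c(v,x)^*$. Taking $v\in\Gamma$ and $v=s$ shows that $T\in M$. Finally,
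$$\langle T(x)\delta_e,\delta_e\rangle=\sum_{w\in W(x)}\tau(w,x)^2$$
is at least $1$ on $\Omega_1$, and at most $1/2$ on $\Omega_0\setminus\Omega_1$ by \eqref{eq-rows}. So $T$ is not essentially constant, and $T\notin\rL(\Gamma)$.
\end{proof}

\section{Proofs of the main results}

We return to the setting of the introduction. Let $K_G<G$ be the maximal compact subgroup in the chosen Iwasawa decomposition and $\Xi$ the Harish-Chandra function of $G$. Denote by $\lambda_G$ and $\rho_G$ the regular representations of $G$. We need two classical estimates.
\begin{itemize}
\item[(F4)] (\cite[Theorem 2]{CHH88}.) If $\xi,\xi'\in\rL^2(G)$ are $\rho_G(K_G)$-invariant, then $|\langle\xi,\rho_G(g)\xi'\rangle|\leq\Xi(g)\|\xi\|\|\xi'\|$ for all $g\in G$.
\item[(F5)] (\cite[Proposition 7.15]{Kn86}.) The function $\Xi$ is bi-$K_G$-invariant, and there are $c_1,c_2>0$ such that $\Xi(\exp t)\leq c_1e^{-c_2\|t\|}$ for all $t\in\mathfrak a$.
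\end{itemize}
Since $H=(H\cap K_G)\times A$, it follows from (F5) that $\int_H\Xi(h)\dd h<\infty$.

\begin{lem}\label{lem-tempered}
Every relatively compact Borel set $\Omega\subset G/H$ with $m(\Omega)=1$ is tempered for the action $\Gamma\acts G/H$.
\end{lem}

\begin{proof}
Normalize the Haar measures of the unimodular groups $G$ and $H$ compatibly with $m$. Choose a nonnegative, right $K_G$-invariant function $\psi\in{\rm C}_c(G)$ such that $\overline\psi(gH)=\int_H\psi(gh)\dd h$ is at least $1$ on $\Omega$. For $\gamma\in\Gamma$, unfolding gives
$$\mu(\gamma)\leq\int_{G/H}\overline\psi(\gamma^{-1}x)\overline\psi(x)\dd m(x)=\int_H\mu_h(\gamma)\dd h,\qquad\text{where }\mu_h(\gamma)=\langle\lambda_G(\gamma)\psi,\rho_G(h)\psi\rangle.$$

As $\Gamma$ is discrete, the $\Gamma$-translates of $\supp\psi$ have bounded overlap. So $J\delta_\gamma=\lambda_G(\gamma^{-1})\psi$ defines a bounded operator $J:\ell^2(\Gamma)\to\rL^2(G)$, whose range consists of $\rho_G(K_G)$-invariant vectors. We have $\langle J\delta_{\gamma'},\rho_G(h)J\delta_{\gamma\gamma'}\rangle=\mu_h(\gamma)$ for all $\gamma,\gamma'\in\Gamma$. By (F4), this implies $\|\mu_h\|_\lambda\leq\|J\|^2\,\Xi(h)$.

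Let $C\subset H$ be compact. For $h\in C$, the function $\mu_h$ is supported in the finite set $F=\Gamma\cap(\supp\psi)C^{-1}(\supp\psi)^{-1}$. Therefore
$$\|\mu\one_{\Gamma\setminus F}\|_\lambda\leq\|J\|^2\int_{H\setminus C}\Xi(h)\dd h,$$
and the right-hand side tends to $0$ as $C$ exhausts $H$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
By (F1), (F3) and Lemma \ref{lem-tempered}, Corollary \ref{cor-exotic} applies to $\Gamma\acts G/H$. This proves Theorem \ref{thmB} and the first assertion of Theorem \ref{thmA}.

Let $Y$ be one of the factors from Corollary \ref{cor-exotic}(i). Assume by contradiction that $Y\cong G/L$ for some closed $H<L<G$. We get a $\Gamma$-equivariant map $\pi:G/H\to G/L$ that is countable-to-one on some conull set. Since null sets have null saturation, $\pi$ is not finite-to-one on any conull set.

The Lie algebra $\mathfrak l$ contains $\mathfrak h$, the zero weight space of $\mathfrak a$ in $\mathfrak g$, so it is its own normalizer. Hence the map $gL\mapsto\Ad(g)\mathfrak l$ from $G/L$ to the Grassmannian of $\mathfrak g$ has countable fibers. Let $\beta$ be its composition with $\pi$. We show that $\beta$ is $G$-equivariant, which is a simple instance of the results of \cite{BFGW12}.

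The map $\widetilde\beta(\Gamma g)=\Ad(g)^{-1}\beta(gH)$ on $\Gamma\backslash G$ satisfies $\widetilde\beta(zh)=\Ad(h)^{-1}\widetilde\beta(z)$ for $h\in H$. Pick $a\in A$ with $p_i(a)\neq e$ for all $i$. As $\Ad(a)$ is diagonalizable with positive eigenvalues, all its orbits in the Grassmannian converge. By Poincar\'e recurrence, almost every value of $\widetilde\beta$ is fixed by $a$. So $\widetilde\beta$ is $a$-invariant, and by (F1) it is essentially equal to a single $H$-invariant subspace $\mathfrak l'$.

Thus $\beta$ coincides almost everywhere with the projection $G/H\to G/R$, where $R$ is the stabilizer of $\mathfrak l'$. Since $\beta$ is countable-to-one on a conull set, Fubini's theorem shows that $R/H$ is countable. Then $\mathfrak r=\mathfrak h$. So $R$ normalizes $\mathfrak a$, which is the set of $\R$-diagonalizable elements in the center of $\mathfrak h$. It follows that $R/H$ embeds in the Weyl group and is finite. Then $\beta$, and hence $\pi$, is finite-to-one on a conull set. This is a contradiction.
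\end{proof}

For the last two theorems, we use Suzuki's theorem \cite[Theorem 3.6]{Su18}: if $X\to X'$ is a factor map between essentially free nonsingular actions of a countable group $\Gamma$, then every von Neumann algebra between $\rL(\Gamma\acts X')$ and $\rL(\Gamma\acts X)$ equals $\rL(\Gamma\acts Y)$ for an intermediate factor $X\to Y\to X'$.

\begin{proof}[Proof of Theorem \ref{thmC}]
(i) Let $M=\rL(\Gamma\acts G/L)$ with $L\neq G$. The Lie algebra $\mathfrak l$ is $\Ad(A)$-invariant and contains $\mathfrak h$, so it is the direct sum of the subalgebras $\mathfrak l_i=\mathfrak l\cap\mathfrak g_i$. For some $i$, we have $0\neq\mathfrak l_i\neq\mathfrak g_i$. The normalizer $L_i$ of $\mathfrak l_i$ in $G_i$ is then a proper closed subgroup containing $p_i(L)$. So $M$ contains $\rL^\infty(G_i/L_i)\neq\C1$, whose elements are $G_i$-continuous.

(ii) By Theorem \ref{thm-continuous}, the algebra $M\cap\rL^\infty(G_i/H_i)$ is nontrivial. It is invariant under $p_i(\Gamma)$, hence under $G_i$. By (F2), it equals $\rL^\infty(G/R_0)$, where $R_0=p_i^{-1}(L_i)$ for a closed subgroup $H_i<L_i\lneq G_i$. By (F3) and Suzuki's theorem, $M=\rL(\Gamma\acts Y)$ with $\rL^\infty(G/R_0)\subset\rL^\infty(Y)$.

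Assume now that $G_i=\PSL_n(\K)$ with $\K=\R$ or $\C$. We may take $H_i$ to be the diagonal subgroup. The Lie algebra $\mathfrak l_i$ of $L_i$ is spanned over $\K$ by $\mathfrak h_i$ and some of the matrix units $e_{jk}$, $j\neq k$. Since $[e_{jk},e_{kl}]=e_{jl}$ for $j\neq l$, the space $\mathscr A=\K1+\mathfrak l_i$ is a proper associative subalgebra of $\mathbf M_n(\K)$. It is normalized by $L_i$.

If the radical $\mathscr J$ of $\mathscr A$ is nonzero, then $L_i$ preserves the nonzero proper subspace $\mathscr J\K^n$, and so $R_0$ lies in a proper parabolic subgroup. Otherwise, $\mathscr A$ is block diagonal with at least two blocks, up to a permutation of the basis. The central elements of $\mathscr A$ with positive spectrum and determinant one then form a nontrivial subgroup of $A$ normalized by $R_0$. In both cases, Theorem \ref{thm-relative} and (F2) show that $Y$ is homogeneous.
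\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
By the NFT \cite[Theorem 3.3]{BH22}, every von Neumann algebra between $\rL(\Gamma)$ and $\rL(\Gamma\acts G/P)$ equals $\rL(\Gamma\acts G/Q)$ for a parabolic subgroup $Q$ containing $P$. So $M$ contains $\rL(\Gamma\acts G/Q)$ for some parabolic subgroup $Q\neq G$. By (F3) and Suzuki's theorem, $M=\rL(\Gamma\acts Y)$ with $\rL^\infty(G/Q)\subset\rL^\infty(Y)$. Theorem \ref{thm-relative}, applied with $R_0=Q$, shows that $Y$ is homogeneous.
\end{proof}

\begin{rem}
The proof of Lemma \ref{lem-tempered} uses only that $\Gamma$ is discrete and that $H$ is a closed unimodular subgroup on which $\Xi$ is integrable. So Corollary \ref{cor-exotic} applies to every such pair for which $\Gamma\acts G/H$ is ergodic and essentially free. We do not classify the exotic factors. In particular, we do not know whether, for a higher rank lattice, every $\Gamma$-factor of the double boundary is a countable-to-one image of a homogeneous one.
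\end{rem}

\end{document}
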